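# Trichotomy Result on Spin Correlations of the Homogeneous Potts Model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the complexity of multi-point spin correlations of the ferromagnetic $q$-state Potts model on the infinite lattice $\mathbb Z^d$, with equal couplings and no field, at every fixed temperature above the critical one. The correlations are computable in polynomial time if $d=1$ or $q=d=2$. They are #P-hard in all other cases, including the three-dimensional Ising model. For $q=2$ they have a fully polynomial randomized approximation scheme. For $q\ge3$ and $d\ge2$ they are NP-hard to approximate, even within exponential factors.

## 1 Introduction

The Potts model is a standard model of a ferromagnet. Each vertex of a graph carries a spin in $\mathbb Z_q$. A configuration has weight $e^{\beta h}$, where $h$ is the number of edges whose ends carry equal spins and $\beta>0$ is the inverse temperature. The case $q=2$ is the Ising model. The sum of all weights, the *partition function*, is a specialization of the Tutte polynomial.

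In physics the graph is the lattice $\mathbb Z^d$, and the basic observables are the *correlation functions*, such as the expected product of $n$ Ising spins in the infinite-volume limit. Onsager [19] solved the Ising model on $\mathbb Z^2$, and its correlations can be expressed by Pfaffians [9, 16, 18]. No comparable formula is known for the Ising model on $\mathbb Z^3$, or for $q\ge3$ on $\mathbb Z^2$ at a general temperature.

Complexity theory is often invoked to explain this. Barahona [2] proved NP-hardness for three-dimensional spin glasses, and Istrail [13] extended it to non-planar lattices. Jaeger, Vertigan and Welsh [14] proved that the Potts partition function is #P-hard on general graphs. Vertigan [21] proved it on planar graphs for $q\ge3$. Goldberg and Jerrum [10] showed that Ising pair correlations on an input graph can be approximated for ferromagnets and are hard for antiferromagnets.

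All of these hardness proofs write a computation into the graph or the couplings. They leave open the homogeneous ferromagnet, as has been pointed out repeatedly [5, 22]. Hard translation-invariant models exist [11], but their interactions are designed for the purpose. We know of no published hardness theorem for the homogeneous Ising or Potts model itself. The obstacle is that the usual gadgets are unavailable. We cannot delete an edge or change a coupling, and any two sites interact through infinitely many paths.

In this paper we settle the complexity of the correlation functions throughout the disordered phase. The lattice and the temperature are fixed, and the input only specifies which spins are measured. We prove that the one-dimensional models and the planar Ising model are the only tractable cases. Among the #P-hard cases, the Ising model can be approximated efficiently, and the models with $q\ge3$ cannot unless NP = RP. It is natural to let the number of spins grow. With a bounded number of spins and unary coordinates there are only polynomially many inputs of each length, and NP-hardness would imply NP $\subseteq$ P/poly.

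We overcome the obstacle by spreading the points far apart. A correlation then splits into a sum of products of correlations of small groups, up to a negligible error. We arrange the points so that the surviving products correspond to the solutions of a counting problem and all have the same value. This value has no known formula, but it is a product of correlations, so the oracle supplies it and we divide it out. To control the error at every temperature above the critical one, we combine the exponential decay theorem of Duminil-Copin, Raoufi and Tassion [7] with the coarse-graining method of Campanino, Ioffe and Velenik [4].

Several questions remain. Our proof says nothing about the critical point or the ordered phase. Nor does it rule out a closed formula for the free energy of the three-dimensional Ising model.

## 2 Preliminaries

Fix integers $q\ge2$ and $d\ge1$. Fix $0<\beta<\beta_c$, where $\beta_c=\beta_c(q,d)$ is the critical inverse temperature, with $\beta_c=\infty$ for $d=1$. The Potts model on $\mathbb Z^d$ then has a unique infinite-volume measure.

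A *charged set* is a finite set $A\subset\mathbb Z^d$ with a *charge* $c(x)\in\mathbb Z_q\setminus\{0\}$ at each point. Its correlation is
$$\langle A\rangle=\mathbb E\prod_{x\in A}e^{2\pi i\,c(x)\sigma_x/q},$$
where $\sigma_x$ is the spin at $x$. For $q=2$ this is the expected product of the $\pm1$ spins in $A$. We study the following problem.

**Problem:** $\mathrm{Corr}(q,d,\beta)$.

**Input:** A charged set $A$ and an integer $k$, with $k$ and all coordinates in unary.

**Output:** A rational number within $2^{-k}$ of $\langle A\rangle$.

Distances are measured in the maximum norm $\|\cdot\|$. We write $\Lambda_r=\{x\in\mathbb Z^d:\|x\|\le r\}$ and $\partial\Lambda_r=\{x\in\mathbb Z^d:\|x\|=r\}$. For an integer $L$, the set $LA$ is $A$ scaled by $L$, with the same charges. Constants may depend on $q,d,\beta$.

We use the random-cluster representation. Let $p=1-e^{-\beta}$. On a finite graph, the *free measure* gives a set $\omega$ of *open* edges probability proportional to $(p/(1-p))^{|\omega|}q^{k(\omega)}$. Here $k(\omega)$ is the number of *clusters*, that is, components of the open subgraph. On growing boxes these measures converge to a measure $\phi$ on $\mathbb Z^d$, whose clusters are almost surely finite. We write $x\leftrightarrow y$ if $x$ and $y$ lie in one cluster. An event is *increasing* if opening edges preserves it. The following facts are standard [12, Chapters 1, 3–5].

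- **(P1)** $\phi$ is invariant under lattice symmetries, and increasing events are positively correlated (the FKG inequality). The free measures increase stochastically with the graph and are dominated by $\phi$.
- **(P2)** Given all other edges, an edge is open with probability at least $p_0=p/(p+q(1-p))$.
- **(P3)** Let $\mathrm{Cl}(C)$ be the event that all edges with exactly one end in $C$ are closed. If $C$ is finite, then given $\mathrm{Cl}(C)$ the edges inside $C$ have the free measure on $C$, independently of the edges outside.
- **(P4)** Giving each cluster an independent uniform spin produces the Potts measure.

A set is *neutral* if its charges sum to zero. Let $\mathcal N(A)$ be the event that every cluster meets $A$ in a neutral set. This event is increasing, and (P4) gives
$$\langle A\rangle=\phi(\mathcal N(A)).$$
In particular, two opposite charges at $x$ and $y$ have correlation $\phi(x\leftrightarrow y)$.

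Suppose that $C$ or its complement is finite. Let $F$ depend only on edges inside $C$, and let $E$ be an increasing event that depends only on edges inside the complement. Since $\mathrm{Cl}(C)$ is decreasing, (P3) and FKG give
$$\phi(E\cap F\cap\mathrm{Cl}(C))\le\phi(E)\,\phi(F\cap\mathrm{Cl}(C)).\tag{1}$$
This yields the standard inequality that lets us split a correlation into factors.

**Lemma 2.1.** *Let $S_1,\dots,S_k$ be disjoint finite sets. Let $E_i$ be an increasing event determined by which pairs of points of $S_i$ are connected. Let $\mathrm{Sep}$ be the event that no cluster meets two of the sets. Then*
$$\phi\Big(\mathrm{Sep}\cap\bigcap_iE_i\Big)\le\prod_i\phi(E_i)\le\phi\Big(\bigcap_iE_i\Big).$$

*Proof.* The second inequality is FKG. For the first, let $\mathcal C$ be the union of the clusters meeting $S_1\cup\dots\cup S_{k-1}$, and fix a finite $C$ disjoint from $S_k$. Consider the event that $\mathcal C=C$, that $S_1,\dots,S_{k-1}$ are separated, and that $E_1,\dots,E_{k-1}$ hold. It has the form $F\cap\mathrm{Cl}(C)$ with $F$ as in (1). On this event, $E_k$ holds exactly when it holds using only edges outside $C$. The latter event is increasing and contained in $E_k$. Apply (1), sum over $C$, and use induction on $k$. ∎

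We can now state our theorem. Approximating $\langle A\rangle$ *within a factor* $\Gamma$ means returning a number in $[\langle A\rangle/\Gamma,\ \Gamma\langle A\rangle]$. An FPRAS is a fully polynomial randomized approximation scheme for relative error.

**Theorem 2.2.** *Let $0<\beta<\beta_c(q,d)$ be a polynomial-time computable real number.*

1. *If $d=1$ or $q=d=2$, then $\mathrm{Corr}(q,d,\beta)$ is solvable in polynomial time.*
2. *If $q=2$ and $d\ge3$, then $\mathrm{Corr}(q,d,\beta)$ is #P-hard, and $\langle A\rangle$ has an FPRAS.*
3. *If $q\ge3$ and $d\ge2$, then $\mathrm{Corr}(q,d,\beta)$ is #P-hard. For every fixed $a\geq 1$, it is NP-hard to approximate $\langle A\rangle$ within a factor $\exp(|A|^a)$.*

*The hardness statements hold under polynomial-time Turing reductions for every real $\beta\in(0,\beta_c)$, computable or not.*

The algorithms are reductions to perfect matchings and are given in the Appendix. The FPRAS uses the recent approximation scheme for perfect matchings in general graphs, from the preprints [17, 20]. Nothing else depends on those preprints. Our main work is the hardness, for which we assume $d\ge2$ and use two known theorems.

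**Theorem 2.3** (Duminil-Copin, Raoufi and Tassion [7]). *There is $\gamma>0$ such that, for all $x$ and $r\ge1$, and given any configuration of the edges not inside $x+\Lambda_r$, the probability that $x\leftrightarrow x+\partial\Lambda_r$ is at most $e^{-\gamma r}$.*

In [7, Theorem 1.2] this is stated for the wired measure on a ball. The form above follows because that measure dominates all the conditional measures [12, Chapter 4].

An instance of *planar three-dimensional matching* consists of three disjoint classes of elements and a family of triples, each with one element from each class, such that the incidence graph is planar. The question is whether some subfamily covers each element exactly once.

**Theorem 2.4.** *Counting perfect matchings in 3-regular bipartite graphs is #P-complete (Dagum and Luby [6]). Planar three-dimensional matching is NP-complete, even if each element lies in at most three triples (Dyer and Frieze [8]).*

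## 3 Connection Probabilities From Steiner Trees

For a finite set $B$, let $\tau(B)$ be the probability that $B$ lies in one cluster. Let $\mathrm{St}(B)$ be the infimum of the total length of a tree with vertices in $\mathbb R^d$ whose vertex set contains $B$. We will bound $\tau$ in terms of $\mathrm{St}$.

We first bound $\mathrm{St}$ from below by surrounding the points with cubes, as with the control zones used in geometric matching [15]. Given radii $r_x\ge0$, the *slack* of two points is
$$s(x,y)=\|x-y\|-r_x-r_y .$$

**Lemma 3.1.** *If all pairs of distinct points of $B$ have nonnegative slack, then for any distinct $x,y\in B$,*
$$\mathrm{St}(B)\ge\sum_{w\in B}r_w+\tfrac12\,s(x,y).$$

*Proof.* Take a tree of length $\ell$ containing $B$. There is a walk from $x$ to $y$ that uses the edges of the $x$–$y$ path once and all other edges twice. Its length is at most $2\ell-\|x-y\|$. List $B$ with $x$ first, $y$ last, and the other points in order of first visit. Consecutive points $u,w$ are at distance at least $r_u+r_w$. Hence $2\ell-\|x-y\|\ge2\sum_{w\in B}r_w-r_x-r_y$. ∎

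Taking all radii equal to $1/2$ shows that $|B|\le2\,\mathrm{St}(B)$ when $B\subset\mathbb Z^d$ and $|B|\ge2$.

Next we need a simple form of the mixing property of Alexander [1].

**Lemma 3.2.** *Let $U\subset\mathbb Z^d$ be finite, and let the integer $R\geq 1$ satisfy $(2R+3)^d|U|e^{-\gamma R}\le1/2$. Let $O$ be the set of sites at distance at least $2R+2$ from $U$. If $E$ is increasing and depends only on edges inside $U$, and $F$ depends only on edges inside $O$, then $\phi(E\cap F)\le2\phi(E)\phi(F)$.*

*Proof.* Let $S$ be the set of sites at distance exactly $R+1$ from $U$. Let $G$ be the event that $x\leftrightarrow x+\partial\Lambda_R$ for some $x\in S$. Each cube $x+\Lambda_R$ with $x\in S$ avoids both $U$ and $O$. By Theorem 2.3, $\phi(G\mid E\cap F)\le|S|e^{-\gamma R}\le1/2$. So $\phi(E\cap F)\le2\phi((E\cap F)\setminus G)$.

Let $\mathcal C$ consist of $O$ and all sites connected to $O$. An open path from $U$ to $O$ would pass through $S$ and cause $G$. Thus $\mathcal C$ avoids $U$ unless $G$ occurs. For each set $C$ avoiding $U$, the event $F\cap\{\mathcal C=C\}$ has the form $F'\cap\mathrm{Cl}(C)$, where $F'$ depends only on edges inside $C$. Applying (1) and summing over $C$ gives $\phi((E\cap F)\setminus G)\le\phi(E)\phi(F)$. ∎

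The following lemma gives upper and lower bounds with almost the same rate $\lambda$. We never need to know this rate. The upper bound adapts the skeleton argument of [4].

**Lemma 3.3.** *There is a constant $K_0$ with the following property. For an integer $K\ge K_0$, put $L=2K^2$ and $\varepsilon=K^{-1/2}$. Then there is $\lambda$ with $\gamma L\le\lambda\le L\log(1/p_0)$ such that:*

*(a) $\phi(Lx\leftrightarrow Ly)\ge e^{-(1+\varepsilon)\lambda}$ for all nearest neighbours $x,y\in\mathbb Z^d$;*

*(b) $\tau(LB)\le e^{-(1-\varepsilon)\lambda\,\mathrm{St}(B)}$ for all $B\subset\mathbb Z^d$ with $|B|\ge2$ and $\mathrm{St}(B)\le K$.*

*Proof.* Write $\alpha=\phi(0\leftrightarrow\partial\Lambda_K)=e^{-\kappa K}$. Theorem 2.3 and (P2) give $\gamma\le\kappa\le\log(1/p_0)$. Put $\lambda=\kappa L$.

(a) Some $w\in\partial\Lambda_K$ has $\phi(0\leftrightarrow w)\ge\alpha(2K+1)^{-d}$. By symmetry we may assume $w_1=K$. Reflection in the hyperplane $x_1=K$ fixes $w$ and sends $0$ to $2Ke_1$. Hence FKG gives $\phi(0\leftrightarrow2Ke_1)\ge\alpha^2(2K+1)^{-2d}$. Chaining $K$ such connections,
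$$\phi(0\leftrightarrow Le_1)\ge e^{-\lambda}(2K+1)^{-2dK}\ge e^{-(1+\varepsilon)\lambda}$$
for large $K$.

(b) Let $R=\lceil(d+1)\gamma^{-1}\log K\rceil$ and $M=K+2R+2$. For large $K$, Lemma 3.2 applies to every $U$ with $|U|\le(2K+1)^d$.

Fix $v_0\in LB$, and consider a configuration in which $LB$ lies in one cluster. Given $v_0,\dots,v_i$, put $Y_i=\bigcup_{h\le i}(v_h+\Lambda_{M-1})$. Call a site $v\notin Y_i$ a *candidate* if it is at distance exactly $M$ from some $v_h$ with $h\le i$, and it is joined to $v+\partial\Lambda_K$ by an open path avoiding $Y_i$. If there is a candidate, choose one as $v_{i+1}$. Otherwise stop.

Suppose the process stops at $v_i$, and let $x\in LB\setminus Y_i$. Follow an open path from $x$ to $v_0$, and let $v$ be the last site before it first enters $Y_i$. Then $v$ is at distance $M$ from some $v_h$. As $v$ is not a candidate, $\|x-v\|<K$. So every point of $LB$ is within $M+K\le2M$ of some $v_h$. Joining each $v_h$ to an earlier one at distance $M$, we obtain
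$$L\,\mathrm{St}(B)\le(i+2|B|)M .$$
Therefore the process produces at least
$$N=\lceil L\,\mathrm{St}(B)/M\rceil-2|B|$$
sites after $v_0$. Since $|B|\le2\,\mathrm{St}(B)\le2K$, for large $K$ we have
$$0<\frac LK\,\mathrm{St}(B)\Big(1-O\big(\tfrac{\log K}K\big)\Big)\le N\le2K^2 .$$

There are at most $(N(2M+1)^d)^N$ possible sequences $v_1,\dots,v_N$. Fix one. Let $U_i=(v_i+\Lambda_K)\setminus Y_{i-1}$, and let $E_i$ be the event that an open path inside $U_i$ joins $v_i$ to $v_i+\partial\Lambda_K$. If the process produces this sequence, then all the $E_i$ occur. Each $E_i$ is increasing and has probability at most $\alpha$. Moreover, $U_i$ is at distance at least $M-K=2R+2$ from $U_1,\dots,U_{i-1}$. By Lemma 3.2 and induction, $\phi(E_1\cap\dots\cap E_N)\le(2\alpha)^N$. Summing over the sequences, for large $K$,
$$\tau(LB)\le(K^{d+3}\alpha)^N\le\exp\Big(-\kappa L\,\mathrm{St}(B)\big(1-O(\tfrac{\log K}K)\big)\Big).$$
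This proves (b), since $(\log K)/K=o(\varepsilon)$. ∎

## 4 The Basic Estimate

This section proves Lemma 4.2, from which all the hardness results follow. We first describe the counting problem that a correlation will simulate.

A *board* is a finite subgraph $H$ of $\mathbb Z^d$, not necessarily induced. Some pairwise non-adjacent vertices of degree three are marked as *junctions*. The other vertices are *ordinary*, and each ordinary vertex $v$ has a nonzero charge $c(v)\in\mathbb Z_q$. We require that:

- adjacent ordinary vertices have opposite charges;
- the charges of the three neighbours of each junction sum to zero.

A *solution* is a set of edges of $H$ containing exactly one edge at each ordinary vertex, and none or all three of the edges at each junction. Without junctions, the solutions are the perfect matchings.

Let $H$ have $m$ junctions, and put $D=12m+8$. We define a charged set $P$ with radii. Below, $u$ denotes a unit lattice vector.

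1. Each ordinary vertex $v$ gives a *vertex point* $8Dv$, of radius $2D$ and charge $c(v)$.
2. Each edge $\{v,v+u\}$ gives two *middle points* $8Dv+3Du$ and $8Dv+5Du$, of radius $D$. If $w$ is an ordinary end of the edge, the middle point nearer to $8Dw$ has charge $-c(w)$ and the other has charge $c(w)$. This is consistent when both ends are ordinary.
3. For each junction $v$ and each edge $\{v,v+u\}$, the middle point $8Dv+3Du$ is called a *port*. We add $D-1$ *small points* $8Dv+iu$, for $i=3,5,\dots,2D-1$, of radius $1$. Together with the port they form an *arm*. Charges alternate in sign along the arm, starting from the port.

Let $J_v$ be the union of the three arms at a junction $v$, and let $J_v^\circ$ be $J_v$ without its ports. Each arm has an even number $D$ of points, so $J_v$ is neutral. The three ports have nonzero charges with sum zero. Hence
$$\text{deleting a set of ports from }J_v\text{ leaves a neutral set iff none or all are deleted.}\tag{2}$$

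A *link* is either the pair of middle points of an edge, or a vertex point together with a middle point at distance $3D$ from it. Links are neutral and have slack $0$. Call two points *far* if their slack is at least $D$.

**Lemma 4.1.** *All pairs of distinct points of $P$ have nonnegative slack. A subset of $P$ with at least two points and no far pair is either a link or a subset of some $J_v$.*

*Proof.* The following distances are read off from the coordinates.

- Distinct sites $8Dv$ and $8Dw$ are at distance at least $8D$.
- A middle point is at distance $3D$ from the nearer end of its scaled edge, and at least $5D$ from every other site $8Dv$.
- The middle points of one edge are at distance $2D$. Middle points of different edges are at distance at least $3D$.

So among vertex points and middle points, every pair is a link or is far.

A small point $x\in J_v$ satisfies $\|x-8Dv\|+r_x\le2D$. It therefore has nonnegative slack with the ports of $J_v$, and it is far from every point outside $J_v$. Distinct small points are at distance at least $2$. This proves the first claim.

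Let $B$ have at least two points and no far pair. Suppose some $x\in B$ lies in no $J_v$. Then every other point of $B$ forms a link with $x$. Two points that form links with $x$ are far from each other, so $B$ is a link. Otherwise $B\subseteq\bigcup_vJ_v$. Since junctions are non-adjacent, points of different sets $J_v$ are far, so $B$ lies in one of them. ∎

A solution $z$ determines a partition $\Pi_z$ of $P$ into the following neutral parts:

- for each edge not in $z$, its two middle points;
- for each ordinary vertex, the link containing its vertex point along its edge in $z$;
- for each junction $v$, the set $J_v$ if its edges are in $z$, and $J_v^\circ$ otherwise.

With $K,L,\varepsilon,\lambda$ as in Lemma 3.3, put
$$W_z=\prod_{S\in\Pi_z}\langle LS\rangle,\qquad n=|P|,\qquad\theta=6m+\sum_{x\in P}r_x .$$

**Lemma 4.2.** *Let $K\ge\max(K_0,\mathrm{St}(P))$. Every solution $z$ satisfies*
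$$e^{-(1+\varepsilon)\lambda\theta}\le W_z\le\langle LP\rangle .\tag{3}$$
*Moreover,*
$$\Big|\langle LP\rangle-\sum_zW_z\Big|\le(2n)^ne^{-(1-\varepsilon)\lambda(\theta+4)} .\tag{4}$$

*Proof.* Let $E_z=\bigcap_{S\in\Pi_z}\mathcal N(LS)$. Then $E_z\subseteq\mathcal N(LP)$, and $\phi(E_z)\ge W_z$ by Lemma 2.1. This gives the upper bound in (3).

For the lower bound, we divide each part $S$ into neutral groups and join each group by axis-parallel segments.

- A link needs one segment, of length $\sum_{x\in S}r_x$.
- For $S=J_v$, pair consecutive points on each arm. The total length is again $\sum_{x\in S}r_x$.
- For $S=J_v^\circ$, pair consecutive points on each arm from the outside, leaving the innermost one. The three remaining points carry the negatives of the port charges, so they form a neutral group. Join them to $8Dv$ with total length $9$. Their radii sum to $3$, so the total length is $\sum_{x\in S}r_x+6$.

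If $Lx\leftrightarrow Ly$ for every unit step $xy$ of these segments, then $\mathcal N(LS)$ occurs. Over all parts there are at most $\theta$ unit steps. Now FKG and Lemma 3.3(a) give the lower bound.

We turn to (4). The clusters partition $LP$, and hence $P$; call the parts of this partition *blocks*. On $\mathcal N(LP)$ all blocks are neutral, so each has at least two points. Let $\mathcal B$ be the event that $\mathcal N(LP)$ occurs and some block contains a far pair.

Fix a partition $\pi$ that can arise on $\mathcal B$. By Lemmas 3.1 and 4.1,
$$\sum_{B\in\pi}\mathrm{St}(B)\ge\sum_{x\in P}r_x+D/2=\theta+4 .$$
By Lemma 2.1, the probability that the blocks form $\pi$ is at most $\prod_{B\in\pi}\tau(LB)$. There are at most $n^n$ partitions, so Lemma 3.3(b) gives
$$\phi(\mathcal B)\le n^ne^{-(1-\varepsilon)\lambda(\theta+4)} .\tag{5}$$

**Claim.** On $\mathcal N(LP)\setminus\mathcal B$, exactly one of the events $E_z$ occurs, and the blocks refine $\Pi_z$ for that $z$.

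By Lemma 4.1, each block is a link or lies in some $J_v$. Let $z$ be the set of edges whose two middle points do not form a block. On an edge of $z$, a middle point that is not a port must form a block with its neighbouring vertex point. Each vertex point lies in exactly one block, and this block is a link. Hence $z$ contains exactly one edge at each ordinary vertex.

Now let $v$ be a junction. Its small points, and its ports on edges of $z$, lie in blocks contained in $J_v$. So deleting from $J_v$ the ports on edges outside $z$ leaves a union of blocks, which is neutral. By (2), $z$ contains none or all of the edges at $v$. Thus $z$ is a solution, the blocks refine $\Pi_z$, and $E_z$ occurs.

Suppose $E_{z'}$ also occurs. Each link in $\Pi_{z'}$ then lies in one block. It contains a point outside all the sets $J_v$, so it equals that block. These links determine $z'$ edge by edge, so $z'=z$. This proves the claim.

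By the claim and the first inequality of Lemma 2.1,
$$\langle LP\rangle\le\phi(\mathcal B)+\sum_zW_z .$$
The claim also shows that the events $E_z\setminus\mathcal B$ are disjoint, so
$$\langle LP\rangle\ge\sum_z\big(W_z-\phi(\mathcal B)\big).$$
There are at most $2^n$ solutions, and (4) follows from (5). ∎

Call $K$ *admissible* if
$$K\ge\max(K_0,\mathrm{St}(P)),\qquad\varepsilon(2\theta+6)\le1,\qquad\gamma L\ge n\log(2n)+1 .$$
If $H$ lies in a box of polynomial size, we can find an admissible $K$ of polynomial size. This needs only fixed rational bounds on $K_0$ and $\gamma$, which are built into the reduction.

**Corollary 4.3.** *Let $K$ be admissible. Suppose that $H$ has $s\ge1$ solutions and that all $W_z$ have the same value $W$. Then $|\langle LP\rangle/W-s|\le1/8$.*

*Proof.* By (3) and (4), the difference is at most
$$(2n)^ne^{-\lambda(4-\varepsilon(2\theta+4))}\le(2n)^ne^{-3\lambda}\le e^{-3}<1/8 .\qquad∎$$

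## 5 Case $d\ge3$

We start with a drawing lemma that is also used in Section 6. A site is *even* or *odd* according to the sum of its coordinates.

**Lemma 5.1.** *Let $G$ be a bipartite graph of maximum degree three, with classes $V_0$ and $V_1$. In polynomial time we can draw $G$ in a box of $\mathbb Z^2$ of polynomial size, with the following properties.*

- *The vertices of $V_0$ are at even sites and those of $V_1$ are at odd sites.*
- *Edges are lattice paths of odd length at least three, which meet only at common ends and at crossings.*
- *Crossings are at even sites. The $5\times5$ squares centred at the crossings are disjoint, and each contains only one horizontal and one vertical straight segment of the drawing.*

*If $G$ is planar, there are no crossings.*

*Proof.* Take an orthogonal grid drawing of polynomial size, without crossings if $G$ is planar [3], and scale it by $6$. All vertices and crossings are now at even sites, and the condition on squares holds.

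For each vertex of $V_1$, choose local coordinates in which it is at the origin and no edge leaves it downwards. Move it to $(1,0)$. Lengthen the left edge and shorten the right edge by one step, and reroute the upward edge through $(1,1)$ to $(0,1)$, whenever these edges exist. Every edge now joins an even site to an odd site, so it has odd length. ∎

Replacing an edge by a path of odd length preserves the number of perfect matchings.

**Lemma 5.2.** *If $d\ge3$, then $\mathrm{Corr}(q,d,\beta)$ is #P-hard for every $q\ge2$.*

*Proof.* Let $G$ be a 3-regular bipartite graph with $s$ perfect matchings. By Hall's theorem, $s\ge1$. Draw $G$ by Lemma 5.1. At each crossing, move the two edges of the vertical path that meet the crossing to the plane $x_3=1$, and reconnect them by two unit edges. We obtain a subgraph $H$ of $\mathbb Z^d$ with $s$ perfect matchings. Give even sites charge $1$ and odd sites charge $-1$. Then $H$ is a board without junctions.

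Choose an admissible $K$ of polynomial size. Put
$$g_2=\phi(0\leftrightarrow2DLe_1),\qquad g_3=\phi(0\leftrightarrow3DLe_1).$$
Both are correlations of two opposite charges. If $H$ has $n_0$ vertices and $n_1$ edges, then lattice symmetry shows that every solution has
$$W_z=W=g_3^{\,n_0}\,g_2^{\,n_1-n_0/2}.$$

Query the oracle for $\langle LP\rangle$, $g_2$ and $g_3$. By (3), $W\ge e^{-2\lambda\theta}=2^{-O(L\theta)}$. The factors of $W$ lie in $[W,1]$, and there are at most $n$ of them, counted with multiplicity. Hence $k=O(L\theta+n)$ bits of precision suffice to compute $\langle LP\rangle/W$ within $1/8$. By Corollary 4.3, rounding gives $s$. All queries have polynomial size, so Theorem 2.4 completes the proof. ∎

## 6 Case $q\ge3$

Now $-2$ is a nonzero charge, so a junction can have neighbours of charges $1,1,-2$. We first use such junctions to remove crossings without leaving the plane.

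**Lemma 6.1.** *If $q\ge3$ and $d\ge2$, then $\mathrm{Corr}(q,d,\beta)$ is #P-hard.*

*Proof.* Draw a 3-regular bipartite graph $G$ by Lemma 5.1, and let $X$ be the number of crossings. Replace the $5\times5$ square at each crossing by the gadget in Figure 1.

```
        N---o
            |
o---+---J---+
|   |   |   |
W   J---C---J   E
    |   |   |   |
    +---J---+---o
    |
    o---S
```

*Figure 1: The crossing gadget. The horizontal path enters at W and E, and the vertical path enters at N and S.*

The four vertices J are junctions, and the centre C has charge $-2$. All other vertices of the resulting graph $H$ have charge $1$ at even sites and $-1$ at odd sites. The four corners, marked +, are even. So each junction has neighbours of charges $1,1,-2$, and $H$ is a board.

In a solution, C selects exactly one junction, and this junction covers two adjacent corners. The four choices are exactly the four ways to cover one corner from each diagonal. Thus the inner $3\times3$ grid acts like two new vertices, each adjacent to the two corners of one diagonal. With these new vertices, W is joined to E, and N to S, by disjoint paths of length six. The original segments had length four. Hence the solutions of $H$ correspond bijectively to the perfect matchings of $G$.

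Let $H$ have $n_0$ ordinary vertices and $n_1$ edges. Every solution selects $X$ of the $4X$ junctions, so it has $(n_0+3X)/2$ edges. Any two junctions are related by a lattice symmetry that preserves the charges on their arms. So $h_1=\langle LJ_v\rangle$ and $h_0=\langle LJ_v^\circ\rangle$ do not depend on $v$. With $g_2,g_3$ as in Lemma 5.2, every solution has
$$W_z=g_3^{\,n_0}\,g_2^{\,n_1-(n_0+3X)/2}\,h_1^{X}\,h_0^{3X}.$$
We finish as in Lemma 5.2, with two more oracle queries for $h_0$ and $h_1$. ∎

Junctions also let us encode an NP-complete decision problem.

**Lemma 6.2.** *Let $q\ge3$, $d\ge2$ and $a\geq 1$. It is NP-hard to approximate $\langle A\rangle$ within a factor $\exp(|A|^a)$.*

*Proof.* Take an instance of planar three-dimensional matching as in Theorem 2.4. Draw its incidence graph without crossings by Lemma 5.1, and make the triples junctions. Give the elements of the three classes charges $1$, $1$ and $-2$. Along each path from an element to a triple, let the charges alternate in sign.

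Each path has odd length, so the vertex next to the junction has the charge of the element. We therefore have a board $H$. For the same reason, a solution contains the first edge of a path exactly when it contains the last. So $H$ has a solution exactly when the instance has a matching.

Choose an admissible $K$ of polynomial size that also satisfies
$$\gamma L>n\log(2n)+n^a+(\theta+2)2^a .\tag{6}$$
Let $g=\phi(0\leftrightarrow Le_1)$, which is a two-point correlation. Lemma 3.3 gives $e^{-(1+\varepsilon)\lambda}\le g\le e^{-(1-\varepsilon)\lambda}$. Put $Q=\langle LP\rangle/g^{\theta+2}$.

If $H$ has a solution, then (3) gives
$$Q\ge e^{\lambda(2-\varepsilon(2\theta+2))}\ge e^{\lambda}.$$
If $H$ has no solution, then (4) gives
$$Q\le(2n)^ne^{-\lambda(2-\varepsilon(2\theta+6))}\le(2n)^ne^{-\lambda}.$$
Two calls to the approximation oracle determine $Q$ within a factor $\exp(n^a+(\theta+2)2^a)$. By (6) and $\lambda\ge\gamma L$, the estimate exceeds $1$ exactly when $H$ has a solution. ∎

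Lemmas 5.2, 6.1 and 6.2 prove all the hardness statements of Theorem 2.2.

## Appendix

We give the algorithms of Theorem 2.2.

**The line.** For $d=1$, the edges are independently open with probability $p_0$. If $A$ is not neutral, then $\langle A\rangle=0$. Otherwise $\langle A\rangle=p_0^{\,\ell}$, where $\ell$ counts the edges that have nonzero total charge on their left.

**Passing to a finite box.** Let $d\geq 2$, $n=|A|$, $A\subseteq\Lambda_r$ and $N>r$. Let $\langle A\rangle_N$ be the correlation in $\Lambda_N$ with free boundary. We claim that
$$0\le\langle A\rangle-\langle A\rangle_N\le ne^{-\gamma(N-r)} .\tag{7}$$
The first inequality follows from (P1). For the second, let $\mathcal C$ consist of the complement of $\Lambda_N$ and all sites connected to it. By Theorem 2.3, $\mathcal C$ meets $A$ with probability at most $ne^{-\gamma(N-r)}$. Given any value of $\mathcal C$ that avoids $A$, the remaining edges have the free measure on $\Lambda_N\setminus\mathcal C$, by (P3). By (P1), the conditional probability of $\mathcal N(A)$ is then at most $\langle A\rangle_N$. This proves (7).

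**Passing to perfect matchings.** Let $q=2$ and $t=(e^\beta-1)/(e^\beta+1)$. The high-temperature expansion (see [10]) gives
$$\langle A\rangle_N=Z_A/Z_\emptyset,\qquad Z_T=\sum_Ft^{|F|},$$
where $F$ ranges over the edge sets of the box whose set of odd-degree vertices is $T$. If the box has $m$ edges, changing $t$ by a factor $e^{\pm\eta}$ changes each $Z_T$ by a factor at most $e^{\pm m\eta}$. So we may replace $t$ by a rational approximation.

We express $Z_T$ as a weighted sum of perfect matchings, following Fisher [9]. The edges of the box have weight $t$, and all new edges have weight $1$.

1. Replace each vertex of degree at least four by a path of vertices of degree at most three, which take over its edges in cyclic order. If the old vertex was in $T$, put exactly one new vertex in $T$. Each valid set $F$ extends uniquely to the new edges.
2. Replace each vertex, of degree $j\le3$, by a clique of size $j$, with one incident edge at each clique vertex. A set of incident edges can be completed to cover the clique exactly when its size is congruent to $j$ modulo $2$. The completion is unique.
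3. If the opposite parity is required, move the end of one incident edge to a new vertex, and join that vertex to the same clique vertex by a new edge.

The weighted sum of perfect matchings of the resulting graph is $Z_T$. The construction preserves planarity.

**The planar Ising model.** For $d=2$, take $N=r+O(k+\log n)$ in (7), and compute $t$ to $O(k+\log m)$ bits. Kasteleyn's algorithm [16] evaluates weighted sums of perfect matchings in planar graphs in polynomial time. It gives $Z_A$ and $Z_\emptyset$, and hence $\langle A\rangle$ within $2^{-k}$.

**The Ising model in higher dimensions.** We use the theorem of [20], also proved in [17], that the number of perfect matchings of an arbitrary simple graph has an FPRAS.

If $n$ is odd, then $\langle A\rangle=0$. Otherwise, opening a path from each point to the origin shows that $\langle A\rangle\ge p_0^{\,dnr}$. For relative error $O(\delta)$, it therefore suffices to take $N=r+O(nr+\log(n/\delta))$ in (7). It also suffices to replace $t$ by a fraction $b_1/b_2$, with $b_1,b_2$ polynomial in $m$ and $1/\delta$.

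Multiply all edge weights by $b_2$. This multiplies the matching sum by a known power of $b_2$. Then replace each edge of integer weight $w$ by $w$ parallel paths of length three. We obtain a simple unweighted graph of polynomial size with the same matching sum. Estimating $Z_A$ and $Z_\emptyset$ in this way gives the FPRAS, and completes the proof of Theorem 2.2.
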